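\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\def\CC{{\mathbb{C}}}
\def\PP{{\mathbb{P}}}
\def\EE{{\mathbb{E}}}
\def\OO{{\mathcal{O}}}
\def\rk{\operatorname{rk}}
\def\gr{\operatorname{gr}}
\def\Pic{\operatorname{Pic}}

\begin{document}

\title[Uniform formulae for Betti numbers of surfaces]{Uniform formulae for the Betti numbers of very positive embeddings of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the asymptotic shape of the Betti table of any smooth complex projective surface embedded by $dA+P$, with $A$ ample and $d\to\infty$. For the Veronese embeddings of the plane this answers a question of Ein, Erman and Lazarsfeld. The difference $k_{p,1}-k_{p-1,2}$ is essentially a coefficient of a bivariate rational function. A zero of its amplitude coalesces with the stationary point, precisely in the range of $p$ that carries almost all syzygies. We show that $k_{p,1}$ and $k_{p-1,2}$ are the positive and negative parts of this coefficient, up to an error that is negligible even in that range. After rescaling, the two rows converge to $(a_0-a)_+e^{-a^2/2}$ and $(a-a_0)_+e^{-a^2/2}$, where $a_0=-K_X\cdot A/\sqrt{2A^2}$. In particular, the ranks of the syzygy modules are not unimodal once $d$ is large.
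\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth connected complex projective surface with canonical divisor $K$. Fix an ample divisor $A$ and an arbitrary divisor $P$, and for large $d$ put
\[L=L_d:=dA+P,\qquad V:=H^0(X,L),\qquad v:=\dim V,\qquad r:=v-1.\]
Then $v\sim A^2d^2/2$, and $L$ embeds $X$ in $\PP^r$. Write $R_k:=H^0(X,kL)$. The Betti number $k_{p,q}$ counts the minimal $p$-th syzygies of degree $p+q$ of $\bigoplus_kR_k$ over $\operatorname{Sym}V$. Equivalently, it is the dimension of the homology of the Koszul complex
\[\Lambda^{p+1}V\otimes R_{q-1}\longrightarrow\Lambda^pV\otimes R_q\longrightarrow\Lambda^{p-1}V\otimes R_{q+1}.\]
Outside the rows $q=1$ and $q=2$, only a bounded number of Betti numbers are nonzero. We write $t_+$ for $\max\{t,0\}$, and $[z^p]F$ for the coefficient of $z^p$ in $F$.

Which Betti numbers vanish is largely understood, thanks to Ein and Lazarsfeld \cite{EL12} and Park \cite{Park}. In particular, both rows are nonzero for all but $O(d)$ values of $p$. Much less is known about their size. Ein, Erman and Lazarsfeld \cite{EEL} raised the problem of finding their asymptotic behavior as $d\to\infty$, and singled out the Veronese embeddings of $\PP^2$ as a first challenge (see also \cite{EL18}). They solved the problem for curves, where the limit is Gaussian, and conjectured a Gaussian limit in general. For $\PP^2$ the table has been computed up to $d=6$ \cite{CCDL,BEGY}. Bruce \cite{Bruce} treated certain Hirzebruch surfaces embedded with a fixed degree on the fibers, a situation in which $A$ is not ample. Erman \cite{Erman} obtained order of magnitude bounds from Boij--S\"oderberg theory.

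Our starting point is a phenomenon studied by Lladser \cite{Lla}. The Hilbert series expresses $k_{p,1}-k_{p-1,2}$, up to negligible terms, as
\begin{equation}\label{eq:amp}
[z^pw^v]\,\frac{\mathcal A(z)}{1-w(1+z)},\qquad
\mathcal A(z):=\frac{L^2}{2}\frac{1-z}{(1+z)^3}-\frac{K\cdot L}{2(1+z)^2}+\frac{\chi(\OO_X)}{1+z}.
\end{equation}
In the theory of Pemantle and Wilson \cite{PW}, this coefficient is governed by the stationary point $\zeta=p/(v-p)$. The amplitude $\mathcal A$ has a simple zero at $1+O(1/d)$. It meets $\zeta$ inside the window $p=v/2+O(d)$, where $\binom vp$ is concentrated, and there the coefficient drops from order $d^2\binom vp$ to order $d\binom vp$. This is the change of degree studied in \cite{Lla}. The idea of that paper is to represent the amplitude by a polynomial with parameter-dependent coefficients and to estimate its terms separately, so that the error does not depend on the position of the zero. In our case the polynomial is explicit, and an elementary computation gives a formula for (\ref{eq:amp}) that remains accurate across the whole window.

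We prove that this formula determines each of the two Betti numbers, and not just their difference. This requires the smaller of them to be $o\big(d\binom vp\big)$. An estimate that is merely of lower order than $d^2\binom vp$ would not determine the shape of the table in the window. For a general polarized K3 surface the smaller number is zero, by Voisin's theorem \cite{Voi1,Voi2}. For $L_d$ it is not zero, so no vanishing theorem of that kind is available.

The geometric part of the proof degenerates a hyperplane section to a chain of curves. On each component the cohomology is essentially given by an Euler characteristic, but these Euler characteristics have varying signs. We remove the discrepancy by projecting from about $d\log d$ general points, which frees enough gluing parameters to move degree from one component to the next. Several ingredients are borrowed. Kernel bundles and their filtration by points come from Green and Lazarsfeld \cite{Green,Laz}. General twists of their exterior powers were studied by Farkas, Musta\c t\u a and Popa \cite{FMP}. The degeneration is a limit linear series in the sense of \cite{EH}, and the balancing of components is in the spirit of Hirschowitz's m\'ethode d'Horace \cite{Hir}.

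\section{Main Results with Applications}

Throughout, $X$, $A$ and $P$ are fixed and $d\to\infty$.

\begin{definition}
For $0\le p\le v$ we set
\[\Phi(p):=\Big(1-\frac pv\Big)^2\Big(v-2p-\frac pv\,K\cdot L\Big),\qquad a_0:=-\frac{K\cdot A}{\sqrt{2A^2}}.\]
\end{definition}

\begin{theorem}\label{thm:main}
For every $\varepsilon>0$, uniformly for $\varepsilon\le p/v\le1-\varepsilon$,
\begin{equation}\label{eq:main}
k_{p,1}=\binom vp\Big\{\Phi(p)_++o(d)\Big\},\qquad
k_{p-1,2}=\binom vp\Big\{(-\Phi(p))_++o(d)\Big\}.
\end{equation}
Furthermore,
\begin{equation}\label{eq:overlap}
\sum_p\min\{k_{p,1},k_{p-1,2}\}=o(d\,2^v).
\end{equation}
\end{theorem}

\noindent{\bf Remark 1:} The function $\Phi$ changes sign at a point $p_0=v/2-K\cdot L/4+O(1)$. Formula (\ref{eq:main}) gives an asymptotic equivalent for the larger of $k_{p,1}$ and $k_{p-1,2}$ whenever $|p-p_0|$ is at least a fixed positive multiple of $d$. It shows that the smaller one is negligible, but does not determine its order.

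\medskip

If $(2p-r)/\sqrt r\to a$ then $\Phi(p)/\sqrt v\to(a_0-a)/4$ and $\binom vp\sim2^v\sqrt{2/(\pi v)}\,e^{-a^2/2}$. The next result is therefore immediate from the theorem.

\begin{corollary}\label{cor:limit}
If $p=p_d$ satisfies $(2p-r)/\sqrt r\to a\in\mathbb R$, then
\[\frac{\sqrt{2\pi}}{2^r}\,k_{p,1}\longrightarrow(a_0-a)_+\,e^{-a^2/2},\qquad
\frac{\sqrt{2\pi}}{2^r}\,k_{p,2}\longrightarrow(a-a_0)_+\,e^{-a^2/2}.\]
\end{corollary}

\noindent{\bf Remark 2:} For surfaces these limit laws take the place of the Gaussian law predicted in \cite[Conjecture B]{EEL}. They depend on $(X,A,P)$ only through the number $a_0$.

\medskip

\noindent{\bf Application 1. (Veronese Surfaces.)} For $X=\PP^2$ and $L=\OO(d)$ we have $v=\binom{d+2}2$, $K\cdot L=-3d$ and $a_0=3/\sqrt2$. Let $Z$ be a standard normal variable. Summing Lemma \ref{lem:amp} below over $p$, and using (\ref{eq:overlap}) and the central limit theorem, we find
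\[\sum_{p,q}k_{p,q}\sim\frac{\EE|Z-a_0|}{4\sqrt2}\;d\,2^v=(0.377\ldots)\,d\,2^v.\]
The first row is supported, in the limit, on $a<3/\sqrt2$. The second row carries the fraction $\EE(Z-a_0)_+/\EE|Z-a_0|$ of all syzygies, which is about $0.3$ percent. Since $a_0$ is more than two standard deviations from the center, the first row looks much like a normal curve, as was observed for $d=5,6$ in \cite{BEGY}.$\Box$

\medskip

\noindent{\bf Application 2. (Ranks of the Syzygy Modules.)} The $p$-th free module in the minimal resolution has rank $\sum_qk_{p,q}$. The rows $q\ne1,2$ vanish in the window, so by Corollary \ref{cor:limit} this rank, multiplied by $\sqrt{2\pi}\,2^{-r}$, converges to $|a-a_0|e^{-a^2/2}$. The limit vanishes at $a_0$ and is positive on both sides. Hence, for every surface and all large $d$, the sequence of ranks is not unimodal. The limit has two peaks, at $a=\big(a_0\pm\sqrt{a_0^2+4}\big)/2$.$\Box$

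\section{Proof of Main Results}

Implied constants may depend on $X$, $A$, $P$ and $\varepsilon$. For a vector bundle $E$ we write $\Lambda E:=\bigoplus_p\Lambda^pE$.

\subsection{The vanishing amplitude}

Take $d$ so large that $L$ is very ample and $H^i(X,kL)=0$ for all $i,k\ge1$. Let $M$ be the kernel of $V\otimes\OO_X\to L$. It has rank $r$ and determinant $L^{-1}$, and there are exact sequences
\begin{equation}\label{eq:wedge}
0\to\Lambda^pM\to\Lambda^pV\otimes\OO_X\to\Lambda^{p-1}M\otimes L\to0.
\end{equation}
The following consequences are standard \cite{Green,Laz}. We have $k_{p,0}=0$ for $p\ge1$, and
\[k_{p,1}=h^0(\Lambda^pM\otimes L)-\tbinom v{p+1},\qquad k_{p+1-q,q}=h^{q-1}(\Lambda^pM\otimes L)\quad(q\ge2).\]
Thus the rows $q\ge4$ vanish, and by Serre duality
\begin{equation}\label{eq:dual}
k_{p-1,2}=h^1(\Lambda^{r-p}M\otimes K),\qquad k_{p-2,3}=h^0(\Lambda^{r-p}M\otimes K)\le h^0(K)\tbinom v{p+1}.
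\end{equation}

\begin{lemma}\label{lem:amp}
Uniformly for $0\le p\le v$,
\[k_{p,1}-k_{p-1,2}=\binom vp\Phi(p)+O\left(\binom vp+\binom v{p+1}\right).\]
\end{lemma}

\noindent{\bf Proof:} By Riemann--Roch, $\sum_k(-z)^k\dim R_k=1-z\mathcal A(z)$. Hence $\sum(-1)^qk_{p,q}z^{p+q}=(1+z)^v(1-z\mathcal A(z))$, and the coefficient of $z^{p+1}$ gives
\[k_{p,1}-k_{p-1,2}+k_{p-2,3}=[z^p](1+z)^v\mathcal A(z)-\tbinom v{p+1}.\]
In the variable $y=1/(1+z)$ the amplitude is the polynomial
\[\mathcal A=L^2\,y^3-\tfrac12(L^2+K\cdot L)\,y^2+\chi(\OO_X)\,y,\]
whose coefficients are $O(v)$. We estimate its terms separately (compare \cite[Remark 3]{Lla}). For $j\le3$,
\[[z^p](1+z)^vy^j=\tbinom{v-j}p=\tbinom vp\big\{(1-p/v)^j+O(1/v)\big\}.\]
Substituting $L^2=2v+K\cdot L-2\chi(\OO_X)$ yields $[z^p](1+z)^v\mathcal A=\binom vp\{\Phi(p)+O(1)\}$. The term $k_{p-2,3}$ is bounded in (\ref{eq:dual}).$\Box$

\medskip

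The next lemma will let us pass from averages over $p$ to individual values. Its proof is a linear version of the local LYM inequality.

\begin{lemma}\label{lem:mono}
Put $\kappa_p:=h^0(\Lambda^pM\otimes L)/\binom vp$, and let $\varepsilon v\le p\le p'\le(1-\varepsilon)v$. Then $k_{p,1}/\binom vp=\kappa_p+O(1)$, and
\[0\le\kappa_p-\kappa_{p+1}=O(1),\qquad
k_{p-1,2}\big/\tbinom vp=O\Big(1+k_{p'-1,2}\big/\tbinom v{p'}\Big).\]
\end{lemma}

\noindent{\bf Proof:} The first assertion is clear. Suppose that $Y_p\subset\Lambda^pV\otimes U$ are subspaces such that contraction with any element of $V^*$ maps $Y_p$ into $Y_{p-1}$. Fix Hermitian metrics. Let $\iota_1,\dots,\iota_v$ be the contractions with an orthonormal basis, and let $\Pi_p$ be the orthogonal projection onto $Y_p$. In Hilbert--Schmidt norms,
\[p\dim Y_p=\sum_i\|\Pi_{p-1}\iota_i\Pi_p\|^2\le\sum_i\|\Pi_{p-1}\iota_i\|^2=(v-p+1)\dim Y_{p-1}.\]
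So $\dim Y_p/\binom vp$ is nonincreasing in $p$.

Contractions anticommute with the Koszul differential, so this applies to its kernels and to its images. Therefore $\kappa_p$ is nonincreasing. So is $\kappa'_p$, the dimension of the image of $\Lambda^{p+1}V\otimes R_1$ in $\Lambda^pV\otimes R_2$ divided by $\binom vp$. Since $\kappa_p=v-\frac p{v-p+1}\kappa'_{p-1}$, we get
\[\kappa_p-\kappa_{p+1}\le\Big(\frac{p+1}{v-p}-\frac p{v-p+1}\Big)\dim R_2=O(1).\]
Finally, (\ref{eq:wedge}) and (\ref{eq:dual}) give $k_{p-1,2}=h^0(\Lambda^{r-p-1}M\otimes K\otimes L)+O\big(\binom v{p+1}\big)$. This $h^0$ is again the dimension of the kernel of a Koszul differential. Its quotient by $\binom v{r-p-1}=\binom v{p+2}$ is thus nondecreasing in $p$, and the last assertion follows.$\Box$

\medskip

Most of our work goes into an upper bound for
\[\eta_d:=4\cdot2^{-v}\sum_pk_{p,1}.\]

\begin{lemma}\label{lem:curve}
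For every curve $C\in|L|$ we have $2^{-r}h^0(C,\Lambda M\otimes L)=\eta_d+O(1)$.
\end{lemma}

\noindent{\bf Proof:} Let $g\in V$ define $C$. Multiplication by $g$, from $\Lambda^pM$ to $\Lambda^pM\otimes L$, factors through $\Lambda^{p+1}V\otimes\OO_X$ by $\sigma\mapsto g\wedge\sigma$. Its rank on $H^1$ is therefore at most $h^1(\OO_X)\binom v{p+1}$. The restriction sequence and (\ref{eq:wedge}) now give
\[h^0(C,\Lambda^pM\otimes L)=k_{p,1}+k_{p-1,1}+O\Big(\tbinom vp+\tbinom v{p+1}\Big).\]
Sum over $p$.$\Box$

\subsection{An auxiliary curve}

If a vector space $W$ of sections generates a line bundle $G$ on a curve, we write $M_W$ for the kernel of $W\otimes\OO\to G$. We allow $W\to H^0(G)$ to have a kernel, and we write $M_G$ when $W=H^0(G)$. Let $D$ be an effective Cartier divisor such that the subspace $W(-D)$ of sections vanishing on $D$ generates $G(-D)$. By the snake lemma,
\begin{equation}\label{eq:points}
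M_W/M_{W(-D)}=\ker\big((W/W(-D))\otimes\OO\to G|_D\big).
\end{equation}
If $D$ consists of distinct smooth points imposing independent conditions on $W$, this quotient is $\bigoplus_{x\in D}\OO(-x)$.

We use two standard facts about an integral nodal curve $\Gamma$ of arithmetic genus $\gamma$. Line bundles of degree at least $2\gamma$ are globally generated and have $H^1=0$. The Abel map from $k$-tuples of smooth points to $\Pic^k\Gamma$ is dominant for $k\ge\gamma$.

Fix $m\ge2$ with $mA$ very ample, and put $\rho:=(mA)^2$.

\begin{lemma}\label{lem:gamma}
For every $e\ge1$ there are an integral nodal curve $\Gamma\in|emA|$ of arithmetic genus $\gamma=\rho e^2/2+O(e)$, an integer $b=2\gamma+O(e)$ with $b>2\gamma$, and integers $\omega_1,\dots,\omega_{b-\gamma}\in[0,\rho]$ with the following properties. All but $O(e)$ of the $\omega_i$ equal $2$. If $\nu:\tilde\Gamma\to\Gamma$ is the normalization and $B\in\Pic^b\Gamma$, then $\nu^*M_B$ has a filtration whose quotients are line bundles of degrees $-\omega_i$.
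\end{lemma}

\noindent{\bf Proof:} Choose a finite map $X\to\PP^2$ that pulls $\OO(1)$ back to $mA$. It has degree $\rho$. Let $\Gamma$ be the preimage of a general translate of a rational nodal plane curve of degree $e$. The fiber product $\tilde\Gamma:=X\times_{\PP^2}\PP^1$ is smooth by Kleiman's transversality theorem \cite{Kle}. It is connected by the theorem of Fulton and Hansen \cite{FH}, because $\dim X+\dim\PP^1>2$. The nodes of the plane curve avoid the branch locus. So $\Gamma$ is integral and has $\delta=\rho\binom{e-1}2$ nodes, and by adjunction $\tilde\Gamma$ has genus $\tilde\gamma=\gamma-\delta=O(e)$.

Let $F$ be a fiber of $\tilde\Gamma\to\PP^1$. Put $k:=2\tilde\gamma+1$ and $b:=2\delta+\rho k+\tilde\gamma$. Let $x_i,x_i'$ be the preimages of the $i$-th node, and set $\tilde B:=\nu^*B\big(-\sum(x_i+x_i')\big)$. The space $H^0(\tilde B)$ consists of the sections of $B$ vanishing at all nodes, and has codimension $\delta$ in $H^0(B)$. Hence (\ref{eq:points}) gives $\nu^*M_B/M_{\tilde B}=\bigoplus_i\OO(-x_i-x_i')$.

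The bundle $\tilde B(-kF)$ has degree $\tilde\gamma$, so it has a nonzero section. Adding the zeros of this section one at a time, we obtain a chain of globally generated line bundles
\[\OO\subset\OO(F)\subset\dots\subset\OO(kF)\subset\dots\subset\tilde B.\]
By (\ref{eq:points}), each step after $\OO(kF)$ contributes to $M_{\tilde B}$ a line bundle of degree $-1$. Each earlier step contributes a subsheaf of colength $\rho$ in a trivial bundle. That subsheaf does not depend on $B$, and it is filtered by line bundles with degrees in $[-\rho,0]$. Since $\rk M_{\tilde B}=O(e)$, the lemma follows.$\Box$

\medskip

For a set $I$ of indices write $\omega(I):=\sum_{i\in I}\omega_i$.

\begin{lemma}\label{lem:twist}
Let $G_0,\dots,G_N$ be line bundles on $\Gamma$ of degree at least $b+4\gamma$, and let $\Xi\subset\Pic\Gamma$ be finite. There are sets $Q_j$ of smooth points such that $B_j:=G_j(-Q_j)$ has degree $b$ and the following holds. For all $j<N$, $i,i'\ge0$, $\xi\in\Xi$, $J\subset Q_j$ and $J'\subset Q_{j+1}$,
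\begin{multline*}
h^0\big(\Lambda^iM_{B_j}\otimes\Lambda^{i'}M_{B_{j+1}}\otimes\xi(-J-J')\big)\\
\le\sum_{|I|=i,\ |I'|=i'}\big(\deg\xi+1-\gamma-|J|-|J'|-\omega(I)-\omega(I')\big)_+,
\end{multline*}
provided that $\gamma\le|J|\le|Q_j|-\gamma$. For the remaining $J$ the inequality holds after adding $\gamma$ to each summand.
\end{lemma}

\noindent{\bf Proof:} For the last assertion, pull back to $\tilde\Gamma$, apply Lemma \ref{lem:gamma}, and use $h^0\le(\deg+1)_+$ for line bundles.

Now fix $B,B'\in\Pic^b\Gamma$ and put $E:=\Lambda^iM_B\otimes\Lambda^{i'}M_{B'}$. A line bundle $\zeta$ on $\Gamma$ is given by $\nu^*\zeta$ and gluing constants $\mu_l$. The sections of $E\otimes\zeta$ are the sections $\sigma$ of $\nu^*(E\otimes\zeta)$ with $\sigma(x_l)=\mu_l\sigma(x_l')$ for all $l$. For general $\mu$ this space is no larger than for $\mu=0$, where it equals $H^0\big(\nu^*(E\otimes\zeta)(-\sum x_l)\big)$. A general line bundle on $\tilde\Gamma$ has $h^0=(\deg+1-\tilde\gamma)_+$. So Lemma \ref{lem:gamma} shows that, for $\zeta$ in a dense open subset of each component of $\Pic\Gamma$,
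\[h^0(E\otimes\zeta)\le\sum_{I,I'}\big(\deg\zeta+1-\gamma-\omega(I)-\omega(I')\big)_+.\]

By semicontinuity, each of the finitely many required inequalities is an open condition on the ordered tuple $(Q_0,\dots,Q_N)$. It suffices to satisfy them one at a time. Fix $Q_{j+1}$. As $J$ and $Q_j\setminus J$ both have at least $\gamma$ elements, the map sending $Q_j$ to the pair $\big(B_j,\xi(-J-J')\big)$ is dominant. We may therefore fix a general $B_j$ and then take $\zeta=\xi(-J-J')$ general.$\Box$

\subsection{Degeneration to a chain}

Fix an integer $N\ge2$. In this subsection and the next, implied constants may also depend on $N$. Put
\[e:=\Big\lfloor\frac d{m(N+4)}\Big\rfloor,\qquad d':=d-Nme,\qquad w:=\lceil d\log d\rceil,\qquad t:=2(N-1)w.\]
For large $d$ we have $4me\le d'\le5d/(N+4)$. Let $\Gamma$ be given by Lemma \ref{lem:gamma}, and let $f$ be its equation. For $0\le j\le N$ let $E_j:=\OO_\Gamma(L-j\Gamma)$ and $\alpha_j:=\deg E_j$. Then $\alpha_j\ge4\rho e^2-O(e)$, so $\alpha_j-2w\ge b+4\gamma$ for large $d$.

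Since $H^1(X,L-j\Gamma)=0$ for $j\le N+1$, we can write
\[V=V_0\oplus fV_1\oplus\dots\oplus f^NV_N.\]
Here $V_j\subset H^0(L-j\Gamma)$ maps isomorphically onto $H^0(E_j)$ for $j<N$, and $V_N:=H^0(L_{d'})$ maps onto $H^0(E_N)$. We write elements of $V$ as $u=(u_0,\dots,u_N)$.

Choose general $g_j\in V_j$. Their zero sets $\Sigma_j$ on $\Gamma$ are reduced, pairwise disjoint, and avoid the nodes. For $0<j<N$ choose a subset $\Sigma_j'\subset\Sigma_j$ of $w$ points, and let $\Sigma_j'$ be empty for all other $j$. Put $G_j:=E_j(-\Sigma_j')$ and $U_j:=H^0(G_j)$. We regard $U_j$ as a subspace of $V_j$, choosing a splitting when $j=N$. Let $W\subset V$ be defined by the $t$ conditions
\begin{equation}\label{eq:W}
u_j(x)=0,\qquad\frac{u_{j-1}(x)}{g_{j-1}(x)}=\frac{u_{j+1}(x)}{g_{j+1}(x)}\qquad(x\in\Sigma_j',\ 0<j<N).
\end{equation}
Sections of $G_i$ can take arbitrary values on $\Sigma'_{i-1}$, and likewise on $\Sigma'_{i+1}$. Thus we may prescribe two consecutive components of $u$ and solve (\ref{eq:W}) outward from them. This shows that the conditions are independent, and that the projections
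\[\pi_j:W\to U_j\oplus U_{j+1}\quad(0\le j<N),\qquad W\to V_N\]
are surjective. We view $g_j$ as a section of $G_j$ and define, on $\Gamma$,
\[M_j:=\ker\big(W\otimes\OO_\Gamma\to G_j\otimes G_{j+1}\big),\qquad u\mapsto u_jg_{j+1}-u_{j+1}g_j.\]
This map is surjective because $g_j$ and $g_{j+1}$ have no common zero. So $M_j$ is a bundle of rank $r-t$.

Group the indices $1,\dots,t$ into pairs, and attach one pair to each point of $\bigcup\Sigma_j'$. Given $T\subset\{1,\dots,t\}$, let $\Sigma_j''\subset\Sigma_j'$ be the set of points whose pair has exactly one member in $T$. Put $n_j:=|\Sigma_j''|$, and let $n_j'$ be the number of points of $\Sigma_j'$ whose pair lies inside $T$.

\begin{lemma}\label{lem:chain}
The bundles $M_{j-1}$ and $M_j$ have the same fiber, as a subspace of $W$, at each point of $\Sigma_j'$. For each $T$ there are line bundles $\xi_0,\dots,\xi_{N-1}$ on $\Gamma$, with
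\[\deg\xi_j=\alpha_j-n_j'-n_{j+1}',\]
and identifications of the fibers of $\xi_{j-1}$ and $\xi_j$ over $\Sigma_j''$, with the following property. For nonzero constants $\lambda=(\lambda_x)$, let $\mathcal K_{T,\lambda}$ be the space of tuples $\sigma_j\in H^0(\Lambda M_j\otimes\xi_j)$, $0\le j<N$, such that
\begin{equation}\label{eq:glue}
\lambda_x\sigma_{j-1}(x)=\sigma_j(x)\qquad(x\in\Sigma_j'',\ 0<j<N).
\end{equation}
Then
\[\eta_d\le\eta_{d'}+2^{-r}\sum_T\min_\lambda\dim\mathcal K_{T,\lambda}+O(1).\]
\end{lemma}

\noindent{\bf Proof:} {\it General points.} Consider tuples $(g,x_1,\dots,x_t)$ with the following properties: $g\in V$ is nonzero; the $x_i$ are distinct smooth points of $C=\{g=0\}$ that impose independent conditions on $V$; and, with $D=\sum x_i$, the space $V(-D)$ generates $L|_C(-D)$. These tuples form an open subset of a vector bundle over an open subset of $X^t$. The construction below shows that this set is nonempty, so it is irreducible. Let $D_T:=\sum_{i\in T}x_i$, and let $h_T$ be the generic value of
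\begin{equation}\label{eq:hT}
h^0\big(C,\Lambda M_{V(-D)}\otimes L(-D_T)\big).
\end{equation}
By semicontinuity $h_T$ is also the minimal value. By (\ref{eq:points}) and Lemma \ref{lem:curve},
\[\eta_d\le2^{-r}\sum_Th_T+O(1).\]
The parameter space is stable under permutations of the points, so $h_T$ depends only on $|T|$. To bound $h_T$ we may therefore order each pair as we please. We do so in such a way that, whenever a pair has exactly one member in $T$, that member is the first.

{\it The chain.} Let $s$ be a coordinate on $\CC$. Blow up $X\times\CC$ along the ideal
\[\mathfrak a:=\prod_{i=1}^N(f,s^i)=\big(s^{c_j}f^j:0\le j\le N\big),\qquad c_j:=\tbinom{N-j+1}2.\]
Locally this is the pullback of a toric blow-up of the plane under the flat map $(f,s)$. Hence the fiber over $s=0$ is reduced. It is a chain consisting of $\PP^1$-bundles $S_0,\dots,S_{N-1}$ over $\Gamma$ followed by $X$, and $z=f/s^{N-j}$ is a fiber coordinate on $S_j$. Each $u\in V$ defines a section $\sum_js^{c_j}f^ju_j$ of the line bundle $\mathfrak aL$. This section restricts to $u_j+zu_{j+1}$ on $S_j$ and to $u_N$ on $X$.

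The section given by $(g_0,\dots,g_N)$ cuts out a flat family of curves. For $s\ne0$ these curves belong to $|L|$. For $s=0$ we obtain $C_0\cup\dots\cup C_N$, where $C_j\subset S_j$ is a copy of $\Gamma$ for $j<N$, and $C_N=\{g_N=0\}\in|L_{d'}|$. The curves $C_{j-1}$ and $C_j$ meet in nodes along $\Sigma_j$. On $C_j$, with $j<N$, the line bundle is $E_j\otimes E_{j+1}$, and $u$ restricts to $u_jg_{j+1}-u_{j+1}g_j$.

{\it Placing the points.} Let $\tau$ be a small parameter. For $x\in\Sigma_j'$, fix a local coordinate on $\Gamma$ centered at $x$, and let $x_\tau$ be the point with coordinate $\lambda_x\tau$. Place the first member of the pair attached to $x$ at the copy of $x_\tau$ on $C_{j-1}$. Place the second member at the copy on $C_j$. For $\tau\ne0$, vanishing at these two points means that
\[u_j=g_j\,\frac{u_{j-1}}{g_{j-1}},\qquad\frac{u_{j-1}}{g_{j-1}}=\frac{u_{j+1}}{g_{j+1}}\qquad\text{at }x_\tau.\]
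These conditions are holomorphic in $\tau$ and become (\ref{eq:W}) at $\tau=0$. So they define a holomorphic family of subspaces $W_\tau$ of codimension $t$, and $W_0=W$ does not depend on $\lambda$.

On each component, divide the sections in $W_\tau$ by the equation of the marked points lying on it. At $\tau=0$ the resulting sections have no common zero, by the surjectivity of $\pi_j$ and of $W\to V_N$. The same is then true for small $\tau$. The kernels thus form a family of vector bundles on each component. At $\tau=0$ the kernel is $M_j$ on $C_j$ for $j<N$. On $C_N$ it is the direct sum of a trivial bundle and the restriction of the bundle $M$ belonging to $L_{d'}$. The kernels on adjacent components have the same fibers at the nodes when $\tau\ne0$, and hence also when $\tau=0$. This proves the first assertion.

For small $\tau\ne0$ the marked points are smooth points of the chain, so they extend to holomorphic sections of the family over a neighborhood of $s=0$. Independence of the conditions and global generation persist for small $s$. Therefore $h_T$ is at most the number (\ref{eq:hT}) computed on the chain.

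{\it The limit $\tau\to0$.} A section counted in (\ref{eq:hT}) is a tuple $(\sigma_0,\dots,\sigma_N)$ of sections on the components that match at the nodes. Use the obvious local frames for the ideals of the points of $D_T$. The matching condition at $x\in\Sigma_j$ is then $q'\sigma_{j-1}(x)=q''\sigma_j(x)$. Here $q'=\lambda_x\tau$ if $x$ carries a pair whose first member is in $T$, and $q'=1$ otherwise. The factor $q''$ is defined in the same way from the second member.

Replace $\sigma_j$ by $\tau^j\sigma_j$, so that the condition becomes $q'\sigma_{j-1}(x)=\tau q''\sigma_j(x)$. Cancel the common power of $\tau$ and let $\tau\to0$. If $x\in\Sigma_j''$ then $(q',q'')=(\lambda_x\tau,1)$, and the limit is (\ref{eq:glue}). At every other node $q'=q''$, and the limit is $\sigma_{j-1}(x)=0$. For each $\tau$, including $0$, these conditions define a surjection onto a sheaf of finite length. Their kernels form a flat family, and semicontinuity applies.

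In the limit $C_N$ is detached from the other components. By Lemma \ref{lem:curve} it contributes $2^{r-t}(\eta_{d'}+O(1))$. The other components contribute $\dim\mathcal K_{T,\lambda}$, where $\xi_j$ is $E_j\otimes E_{j+1}$ twisted down by $\Sigma_{j+1}\setminus\Sigma_{j+1}''$ and by the limit of $D_T\cap C_j$. These two divisors have degrees $\alpha_{j+1}-n_{j+1}$ and $n_{j+1}+n_{j+1}'+n_j'$, which gives the stated degree of $\xi_j$. Summing over the $2^t$ sets $T$ completes the proof.$\Box$

\subsection{Balancing the chain}

Let $\epsilon_1,\epsilon_2,\dots$ be independent random variables taking the values $\pm1/2$ with equal probability, and put
\[\eta_d^*:=\EE\Big(-\tfrac12K\cdot L-2\sum_{i=1}^v\epsilon_i\Big)_+=O(d).\]

\begin{lemma}\label{lem:balance}
There is a constant $c_*$, independent of $N$, such that
\[2^{-r}\sum_T\min_\lambda\dim\mathcal K_{T,\lambda}\le\eta_d^*+\frac{c_*d}{\sqrt N}+o(d).\]
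\end{lemma}

\noindent{\bf Proof:} Apply Lemma \ref{lem:twist} to $G_0,\dots,G_N$. For $\Xi$ take all the bundles $\xi_j(-Y)$, as $j$, $T$ and $Y\subset\Sigma_j'\cup\Sigma_{j+1}'$ vary. Put $U_i':=H^0(B_i)\subset U_i$.

{\it Flags.} Let $U_i^\circ\subset U_i$ consist of the sections vanishing on $\Sigma_{i-1}'\cup\Sigma_{i+1}'$. It has codimension at most $2w$ in $U_i$, and it is contained in $W$. For each $j<N$ choose a linear right inverse $\iota_j$ of $\pi_j$ that restricts to the inclusion on $U_j^\circ\oplus U_{j+1}^\circ$. The kernel of $G_j\oplus G_{j+1}\to G_j\otimes G_{j+1}$ is trivial, generated by $(g_j,g_{j+1})$. Consequently
\[M_j=M_{j,0}\oplus\dots\oplus M_{j,N}\oplus(\text{trivial bundle}),\]
where $M_{j,i}:=\iota_j(M_{G_i})$ for $i\in\{j,j+1\}$, and $M_{j,i}:=U_i^\circ\otimes\OO$ otherwise. In these two cases let $M_{j,i}'\subset M_{j,i}$ be $\iota_j(M_{B_i})$ and $(U_i^\circ\cap U_i')\otimes\OO$, respectively. Define a flag of subbundles of $M_j$ by $F_j^0:=0$ and
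\[F_j^{2i+1}:=F_j^{2i}\oplus M_{j,i}',\qquad F_j^{2i+2}:=F_j^{2i}\oplus M_{j,i}\qquad(0\le i\le N).\]
Every fiber of $M_{j,i}$ meets $U_i$ in a subspace that has codimension $O(w)$ in both. The same is true of $M_{j,i}'$ and $U_i'$. Hence, at a point $x\in\Sigma_j'$, the fibers of $F_{j-1}^l$ and $F_j^l$ meet in a subspace of codimension $O(w)$ in both.

{\it Boxes.} Take a basis of a fiber of $M_j$ adapted to the flag. A subset $I$ of this basis gives a monomial in $\Lambda M_j$. We attach to it the vector $y=y(I)$ with coordinates
\[y_l:=|I\cap F_j^l|-\tfrac12\rk F_j^l\qquad(0\le l\le2N+2).\]
Put $\Delta:=d^{3/4}$, and let $\theta\in[0,1]$ be chosen below. The \emph{box} of $I$ is the integer vector $\beta$ with $\beta_l=\lfloor y_l/\Delta+\theta\rfloor$. Order boxes lexicographically. The condition that the box be at least $\beta$ is preserved when any $y_l$ increases. So the monomials satisfying it span a subbundle of $\Lambda M_j$ that does not depend on the choice of basis. Let $\gr^\beta_j$ denote the quotients of this filtration.

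At each $x\in\Sigma_j'$ choose one basis of the common fiber of $M_{j-1}$ and $M_j$ that is adapted to both flags. Each subset $I$ then has two vectors $y$ and $y'$. Call $I$ \emph{bad} if their boxes differ. For uniformly random $I$, the difference $y_l-y_l'$ is a sum of $O(w)$ independent variables $\pm1/2$. For uniformly random $\theta$, the probability that $I$ is bad is therefore at most $\sum_l\EE|y_l-y_l'|/\Delta=O(\sqrt w/\Delta)$. We can thus fix $\theta$ so that the number of bad subsets, summed over all $x$, is
\begin{equation}\label{eq:bad}
2^{r-t}\,O(w^{3/2}/\Delta)=2^{r-t}\,o(d).
\end{equation}

Fix $T$, and filter $\mathcal K_{T,\lambda}$ by boxes. The quotient indexed by $\beta$ embeds in $\bigoplus_jH^0(\gr_j^\beta\otimes\xi_j)$. Its elements satisfy (\ref{eq:glue}) in each coordinate $I$ that has box $\beta$ for both flags. These linear conditions make sense for all $\lambda_x\in\PP^1$. For general $\lambda$, their solution space is no larger than for any choice of values $\lambda_x\in\{0,\infty\}$, and \emph{this choice may depend on $\beta$}. Such a choice assigns each $x\in\Sigma_j''$ to $C_{j-1}$ or to $C_j$, and requires the coordinates in question to vanish there. Let $Y_j^\beta$ be the set of points assigned to $C_j$. Forcing the bad coordinates to vanish as well costs at most their number. So (\ref{eq:bad}) gives, for any assignments,
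\begin{equation}\label{eq:split}
\min_\lambda\dim\mathcal K_{T,\lambda}\le\sum_{j<N}\sum_\beta h^0\big(\gr_j^\beta\otimes\xi_j(-Y_j^\beta)\big)+2^{r-t}\,o(d).
\end{equation}

{\it One component.} The only nontrivial quotients of the flag of $M_j$ are $M_{B_i}$ and $\bigoplus_{x\in Q_i}\OO(-x)$, for $i=j,j+1$. Therefore each bundle in (\ref{eq:split}) is filtered by bundles of the kind treated in Lemma \ref{lem:twist}. Give weights to an adapted basis of $M_j$: the numbers $\omega_1,\dots,\omega_{b-\gamma}$ on each of $M_{B_j}$ and $M_{B_{j+1}}$, the weight $1$ on each point of $Q_j$ and of $Q_{j+1}$, and $0$ elsewhere. The weights add up to $\deg G_j+\deg G_{j+1}$.

Let $I$ be a uniformly random subset of this basis. Write $\omega(I)$ for its total weight and $\beta$ for its box. Since $|Q_j|\ge4\gamma$, Chebyshev's inequality shows that the exceptional case of Lemma \ref{lem:twist} has probability at most $1/\gamma$. Hence the $j$-th term of (\ref{eq:split}), divided by $2^{r-t}$, is at most
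\begin{equation}\label{eq:one}
\EE\big(\deg\xi_j-|Y_j^\beta|+1-\gamma-\omega(I)\big)_++1.
\end{equation}
Define
\[\psi_i(y):=2(y_{2i+1}-y_{2i})+(y_{2i+2}-y_{2i+1}),\qquad\chi_j(y):=-\tfrac12K\cdot\Gamma-\psi_j(y)-\psi_{j+1}(y).\]
All but $O(e)$ of the $\omega_i$ equal $2$. So $\omega(I)$ differs from $\frac12(\deg G_j+\deg G_{j+1})+\psi_j(y)+\psi_{j+1}(y)$ by a variable of mean absolute value $O(\sqrt e)$. By adjunction, $\frac12(\alpha_j-\alpha_{j+1})+1-\gamma=-\frac12K\cdot\Gamma$.

From now on let $T$ be uniformly random too. Then $|\Sigma_j'|-2n_j'-n_j$ has mean absolute value $O(\sqrt w)$. Using the value of $\deg\xi_j$, we see that the expression inside the brackets in (\ref{eq:one}) equals
\begin{equation}\label{eq:chi}
\chi_j(y)+\tfrac12(n_j+n_{j+1})-|Y_j^\beta|,
\end{equation}
up to an error of mean absolute value $o(d)$.

{\it The assignment.} Let $y^\beta:=\Delta(\beta-\theta)$, so that $y-y^\beta=O(\Delta)$ in the box $\beta$. For $0<j<N$ put
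\[\phi_j:=\chi_j(y^\beta)+\dots+\chi_{N-1}(y^\beta).\]
Assign to $C_j$ a number of points of $\Sigma_j''$ as close as possible to $n_j/2+\phi_j$, and assign the rest to $C_{j-1}$. We miss the target by at most $1+(|\phi_j|-n_j/2)_+$.

For the law of $y$ on any of the components we have $\EE\phi_j^2=O(d^2)$. If $n_j\ge w/4$, then $(|\phi_j|-n_j/2)_+\le2\phi_j^2/w$, which has mean $O(d/\log d)$. The event $n_j<w/4$ has probability $O(1/w)$ and is independent of $I$. So the mean error is $o(d)$. Apart from this error and terms $O(\Delta)$, the quantity (\ref{eq:chi}) vanishes for $j>0$, and equals $\chi_0(y)+\dots+\chi_{N-1}(y)$ for $j=0$. Consequently
\[2^{-r}\sum_T\min_\lambda\dim\mathcal K_{T,\lambda}\le\EE\Big(-\tfrac N2K\cdot\Gamma-\psi_0-2\psi_1-\dots-2\psi_{N-1}-\psi_N\Big)_++o(d),\]
where the $\psi_i$ are evaluated at the random vector $y$ belonging to $M_0$.

The linear combination of the $\psi_i$ on the right has the form $\sum_{i=1}^vw_i\epsilon_i$, with $w_i\in\{0,1,2,4\}$. We have $w_i=2$ on the quotients $M_{0,l}/M_{0,l}'$ with $0<l<N$. The number of other indices is at most $\dim V_0+\dim V_N+Nb+O(w)$. For large $d$ this is at most $cd^2/N$, with $c$ independent of $N$. Hence $\EE|\sum(w_i-2)\epsilon_i|\le d\sqrt{c/N}$. Finally, $NK\cdot\Gamma=K\cdot L-K\cdot L_{d'}$, and $|K\cdot L_{d'}|\le c'd/N$ with $c'$ independent of $N$. The lemma follows.$\Box$

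\subsection{Asymptotic analysis}

We now prove Theorem \ref{thm:main}. For each fixed $N$, Lemmas \ref{lem:chain} and \ref{lem:balance} give
\begin{equation}\label{eq:rec}
\eta_d\le\eta_{d'}+\eta_d^*+\frac{c_*d}{\sqrt N}+o(d),\qquad d'\le\frac{5d}{N+4}.
\end{equation}
Taking $N=6$ we get $\eta_d\le\eta_{d'}+O(d)$ with $d'\le d/2$, so $\eta_d=O(d)$ by induction. Insert this bound for $\eta_{d'}$ in (\ref{eq:rec}), and let first $d$ and then $N$ tend to infinity. We obtain
\[\eta_d\le\eta_d^*+o(d).\]

Let $p$ be a binomial random variable with parameters $v$ and $1/2$. Then $\eta_d=4\,\EE\big[k_{p,1}/\binom vp\big]$ and $\eta_d^*=\EE(v-2p-\frac12K\cdot L)_+$. Moreover,
\[4\Phi(p)-\big(v-2p-\tfrac12K\cdot L\big)=O\big(|p/v-1/2|\,(|v-2p|+d)\big),\]
and the right side has mean $O(1)$. Therefore $\EE\big[k_{p,1}/\binom vp\big]\le\EE\,\Phi(p)_++o(d)$. On the other hand, Lemma \ref{lem:amp} gives $k_{p,1}\ge\binom vp\Phi(p)_+-O\big(\binom vp+\binom v{p+1}\big)$ for every $p$. Together these imply
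\begin{equation}\label{eq:L1}
\EE\,\Big|k_{p,1}\big/\tbinom vp-\Phi(p)_+\Big|=o(d).
\end{equation}
Since $\min\{k_{p,1},k_{p-1,2}\}=k_{p,1}-(k_{p,1}-k_{p-1,2})_+$, formula (\ref{eq:overlap}) follows from (\ref{eq:L1}) and Lemma \ref{lem:amp}.

Fix a constant $c$ so large that $\Phi(p)>0$ for $p\le v/2-cd+1$, and $\Phi(p)\le0$ for $p\ge v/2+cd-1$. By Lemma \ref{lem:mono}, the function inside the absolute value in (\ref{eq:L1}) changes by $O(1)$ at each step when $|p-v/2|\le2cd$. Suppose that, for some $\delta>0$ and infinitely many $d$, its absolute value exceeded $\delta d$ at a point with $|p-v/2|\le cd$. It would then exceed $\delta d/2$ on an interval around that point of length proportional to $d$. As $\sqrt v$ is of order $d$, such an interval has probability bounded away from zero, which contradicts (\ref{eq:L1}). This proves the first formula in (\ref{eq:main}) for $|p-v/2|\le cd$, and Lemma \ref{lem:amp} gives the second.

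In particular, $k_{p,1}/\binom vp=o(d)$ at the right end of this window, and $k_{p-1,2}/\binom vp=o(d)$ at the left end. By Lemma \ref{lem:mono}, the first estimate extends uniformly to all larger $p\le(1-\varepsilon)v$, and the second to all smaller $p\ge\varepsilon v$. In each of these two ranges Lemma \ref{lem:amp} supplies the remaining formula. Theorem \ref{thm:main} is proved.$\Box$

\end{document}
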